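# A formality theorem for orbifold Hochschild cochains

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let a finite group $G$ act on a smooth complex quasi-projective variety $X$. We prove that the sheaf of Hochschild cochains of $[X/G]$, with its whole homotopy Gerstenhaber structure, is graded by polyvector degree shifted by age. For trivial $G$ this is equivalent to the formality theorem of Kontsevich and Tamarkin. For general $G$ it is the corrected formality theorem whose possibility was raised by Căldăraru and Huang. We show that the twisted sectors are rigid over the untwisted one, and use this to transfer Frobenius weights from Hurwitz spaces to Hochschild cochains. The ages come from the $p$-adic valuations of Jacobi sums.

**Contents.** 1. Introduction. 2. Background. 3. Definition of the weights. 4. The untwisted sector. 5. The rigidity of twisted sectors. 6. Jacobi sums and ages. 7. Consequences and open questions.

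## 1. Introduction

**1.1.** The Hochschild cochains of a smooth complex variety $X$ form a sheaf $\mathcal{HH}_X$ of algebras over the little discs operad $E_2$. Chains on $E_2$ are quasi-isomorphic to the Gerstenhaber operad $\mathsf{Ger}$, so we may view $\mathcal{HH}_X$ as a sheaf of dg Gerstenhaber algebras. The formality theorem [Ko, Ta, DTT1] identifies it with the sheaf $\wedge^*T_X$ of polyvector fields. The Lie part of this statement governs deformation quantization. Its effect on cohomology rings was made explicit by Calaque and Van den Bergh [CV].

**1.2.** Formality can be phrased as the existence of a grading. It says that $\mathcal{HH}_X$ has a model with a second grading, called *weight*, in which the product has weight $0$, the bracket has weight $-1$, and $\wedge^qT_X$ has weight $q$. Truncating the weight $q$ part of such a model in degree $q$ recovers the usual statement.

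**1.3.** Now let a finite group $G$ act on $X$. Write $X^g$ for the fixed locus of $g$, $c_g$ for its codimension, and $\omega_g$ for the determinant of its normal bundle. Arinkin, Căldăraru and Hablicsek [ACH] computed $\mathcal{HH}_{[X/G]}$ as a complex:
$$\mathcal{HH}_{[X/G]}\simeq\Big(\bigoplus_{g\in G}\bigoplus_j \wedge^jT_{X^g}\otimes\omega_g[-j-c_g]\Big)^G.$$
See [FPSS] for derived Deligne–Mumford stacks. Negron and Schedler [NS] found the cup product on an associated graded ring, and showed that the direct analogue of formality is false.

Căldăraru and Huang [CH, Introduction] observed that formality might survive for a corrected filtration. Guided by mirror symmetry, they introduced the bigrading
$$\mathrm{HT}^{p,q}([X/G])=\Big(\bigoplus_{g\in G}H^{p-\iota(g)}\big(X^g,\wedge^{q+\iota(g)-c_g}T_{X^g}\otimes\omega_g\big)\Big)^G,$$
and expected it to be multiplicative for Calabi–Yau orbifolds. Here $\iota(g)$ is the age. In this bigrading $\wedge^jT_{X^g}\otimes\omega_g$ has $q=j+\iota(g^{-1})$.

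We prove that this grading exists on cochains and is compatible with all higher operations. The group need not be abelian, and the orbifold need not be Calabi–Yau.

**1.4. Theorem A.** *Let a finite group $G$ act on a smooth complex quasi-projective variety $X$. For a suitable equivalence $C_*(E_2)\simeq\mathsf{Ger}$, the sheaf of $E_2$-algebras $\mathcal{HH}_{[X/G]}$ on $X/G$ is equivalent to a sheaf of dg Gerstenhaber algebras*
$$\mathcal T=\bigoplus_{q\in\mathbb Z}\mathcal T_q,\qquad d\,\mathcal T_q\subset\mathcal T_q,\qquad \mathcal T_q\cdot\mathcal T_{q'}\subset\mathcal T_{q+q'},\qquad[\mathcal T_q,\mathcal T_{q'}]\subset\mathcal T_{q+q'-1}.$$
*The cohomology sheaves of $\mathcal T_q$ are the summands in (1.3) with $j+\iota(g^{-1})=q$.*

**1.5. Corollary B.**

1. *There is a decomposition $\mathrm{HH}^*([X/G])\cong\bigoplus\mathrm{HT}^{p,q}([X/G])$ for which the cup product has bidegree $(0,0)$ and the bracket has bidegree $(0,-1)$.*
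2. *The Hochschild Lie algebra has a minimal $L_\infty$ model whose $k$-ary bracket changes $q$ by $1-k$.*
3. *If $X$ is projective, the formal Kuranishi map $\mathrm{HH}^2\to\mathrm{HH}^3$ can be chosen $\mathbb G_m$-equivariant, where $\mathbb G_m$ acts on $\mathrm{HT}^{p,q}$ with weight $q-1$.*

**1.6.** Before we take invariants, the twisted sectors form a $G$-crossed $E_2$-algebra $B=\bigoplus_gB_g$ with $B_e=\mathcal{HH}_X$. The main step is the following rigidity statement.

**Theorem C.** *The complex of derived derivations of $B$ relative to $B_e$ is acyclic.*

The operations on a crossed algebra are parametrized by Hurwitz spaces, and a Frobenius element assigns weights to them. A compatible grading of $B$ is given by an Euler operator. Classical formality provides this operator on $B_e$, and Theorem C extends it uniquely to $B$. One Massey product, together with Stickelberger's theorem, then determines its eigenvalues.

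**1.7.** Several ingredients come from elsewhere.

- Petersen [Pe] deduced the formality of $E_2$ from Grothendieck–Teichmüller weights, and Cirici and Horel [CiH] developed the method with Frobenius weights.
- Crossed $E_2$-algebras and their relation to Hurwitz spaces appear in [MW, RW]. Twisted brace operations appear in [HLL].
- Our definition of $B$ is a derived form of Davydov's full center [Da].
- Theorem C is analogous to the rigidity of crossed extensions of fusion categories [ENO].

Theorem A gives no closed formula for the product. In particular, we do not decide whether the specific product and Todd correction in [CH, Conjecture A] are the right ones.

**1.8. Plan of the paper.** Section 2 sets up crossed algebras. Section 3 defines the weights and reduces Theorem A to three propositions, which are proved in Sections 4, 5 and 6. Section 5 also proves Theorem C. Section 7 proves Corollary B.

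**1.9. Conventions.** Varieties are smooth over $\mathbb C$, of pure dimension $n$. For a root of unity we write $\langle e^{2\pi it}\rangle=t\in[0,1)$. The age $\iota(g)$ is the sum of $\langle a\rangle$ over the eigenvalues $a$ of $g$ on $T_xX$, for $x\in X^g$.

Categories of complexes are $\infty$-categories, and functors between them are derived. We write $\mathbf{Pr}$ for presentable stable $\mathbb Q$-linear categories and colimit-preserving functors. We bound their size by a large regular cardinal, so that $\mathbf{Pr}$ is itself presentable.

## 2. Background

Here we construct the crossed algebra of twisted Hochschild cochains and describe how it depends on the group.

**2.1. Centers.** We use the following result of Lurie [Lu, §§4.8.5, 5.1.2]. Let $\mathcal S$ be presentably $E_2$-monoidal. Then $B\mapsto\mathrm{RMod}_B(\mathcal S)$ is a functor from $E_2$-algebras in $\mathcal S$ to $\mathcal S$-linear monoidal categories. Its right adjoint takes the endomorphism object of the unit.

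The Hochschild $E_2$-algebra of a $\mathbb C$-linear category $\mathcal C$ is the value of this right adjoint on $\mathrm{End}(\mathcal C)$.

**2.2. Crossed algebras.** Let $\mathcal V_G$ be the monoidal category of $G$-graded complexes over $\mathbb Q$. Apply (2.1), with $\mathcal S=\mathbf{Pr}$, to the monoidal category of $\mathcal V_G$-bimodule categories. We obtain an $E_2$-monoidal category $\mathcal Z_G$, the Drinfeld center, and a monoidal functor $\mathcal V_G\otimes_{\mathcal Z_G}-$ from $\mathcal Z_G$-modules to $\mathcal V_G$-bimodules.

Let $\mathcal B_G$ be the semisimple category of finite-dimensional $\mathbb Q[G]$-modules $y=\bigoplus_g y_g$ with $hy_g=y_{hgh^{-1}}$. Then $\mathcal Z_G=D(\mathcal B_G)$, the category of complexes of ind-objects. The central functor $\mathcal Z_G\to\mathcal V_G$ identifies $\mathcal B_G$ with the classical Drinfeld center. Up to the choice of orientation, its braiding is $u\otimes u'\mapsto gu'\otimes u$ for $u$ of degree $g$.

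A *crossed algebra* with coefficients in an $E_2$-monoidal $\mathcal S\in\mathbf{Pr}$ is an $E_2$-algebra in $\mathcal Z_G\otimes\mathcal S$. Unless we say otherwise, $\mathcal S=D(\mathbb C)$.

Algebras in $\mathcal V_G$-bimodules are algebras under $\mathcal V_G$. A second application of (2.1) therefore gives an adjunction
$$\mathcal M:\{\text{crossed algebras}\}\rightleftarrows\{\mathcal S\text{-linear monoidal categories }\mathcal N\text{ with a monoidal functor }G\to\mathcal N\}:\mathfrak z_G .$$
Here
$$\mathcal M(B)=\mathrm{RMod}_B(\mathcal V_G\otimes\mathcal S),\qquad \mathfrak z_G(\mathcal N)_g=\mathrm{Hom}_{\mathcal N}(g,1),\qquad \mathfrak z_G\mathcal M(B)=B.$$
The associative product on $\mathfrak z_G(\mathcal N)$ is composition in $\mathcal N$, after translation by $G$.

Crossed algebras concentrated in degree $e$ are $E_2$-algebras $R$ with a $G$-action, and for them $\mathcal M(R)=\mathrm{RMod}_R\rtimes G$. Hence the subalgebra $\mathfrak z_G(\mathcal N)_e$ is $\mathrm{End}(1_{\mathcal N})$ with the conjugation action.

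**2.3.** Let $\mathcal B$ be $\mathcal B_G$ or $\mathrm{Rep}_{\mathbb Q}G$. The category $D(\mathcal B)\otimes\mathcal S$ consists of the additive functors $\mathcal B^{op}\to\mathcal S$. It is a monoidal localization of the category of all functors with Day convolution. By [Lu, §2.2.6], an $E_2$-algebra $B$ in it is the same as an additive lax $E_2$-monoidal functor
$$\mathcal B^{op}\to\mathcal S,\qquad y\mapsto B(y)=\mathrm{Hom}(y,B).$$
We have $B_g=B(y^g)$, where $y^g$ is $\mathbb Q[G]$ with the basis vector $a$ placed in degree $aga^{-1}$.

**2.4. Change of group.** By an *operation* we mean a family of functors
$$F:\mathrm{Alg}_{E_2}(D(\mathcal B)\otimes\mathcal S)\to\mathrm{Alg}_{E_2}(D(\mathcal B')\otimes\mathcal S)$$
which commutes with monoidal changes of $\mathcal S$ and lifts $f\otimes\mathrm{id}$ for some additive functor $f:\mathcal B\to\mathcal B'$. We need two examples.

*Restriction* to a subgroup $H$ is the operation $F(B)=\mathfrak z_H\mathcal M(B)$. Its underlying object is $\bigoplus_{h\in H}B_h$.

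For the second, recall that the Morita equivalence between $\mathcal V_G$ and $D(\mathrm{Rep}\,G)$ turns $\mathcal N$ into the monoidal category $\mathcal N^{G\times G}$ of bi-equivariant objects. Its unit is $\bigoplus_g g$, and $\mathrm{End}(\mathcal C)^{G\times G}=\mathrm{End}(\mathcal C^G)$. The operation of *taking invariants* sends $B$ to the endomorphisms of the unit of $\mathcal M(B)^{G\times G}$. Its underlying object is $(\bigoplus_gB_g)^G$.

In both cases the formula for the underlying object shows that the natural base change map is an equivalence. For the same reason the counit $\mathcal M\mathfrak z_G\mathcal N\to\mathcal N$ identifies the restriction of $\mathfrak z_G\mathcal N$ with $\mathfrak z_H\mathcal N$. It also identifies the invariants of $\mathfrak z_G\mathrm{End}(\mathcal C)$ with the Hochschild $E_2$-algebra of $\mathcal C^G$.

**2.5. Lemma.** *Every operation has the form $F(B)=B\circ\psi$ for an ordinary lax braided functor $\psi:\mathcal B'^{op}\to\mathcal B^{op}$. This description is natural in $B$ and in $F$.*

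*Proof.* We first show that $F$ commutes with every colimit-preserving *lax* $E_2$-monoidal functor $\phi:\mathcal S\to\mathcal S'$. Let $\mathcal S''$ be the category of triples $(s',s,s'\to\phi s)$. It is $E_2$-monoidal, and its projections $r:\mathcal S''\to\mathcal S$ and $r':\mathcal S''\to\mathcal S'$ are monoidal. The right adjoint $r^R(s)=(\phi s,s,\mathrm{id})$ is fully faithful, and $\phi=r'r^R$.

The underlying object of $F(r^RB)$ lies in the image of $r^R$. Hence
$$F(r^RB)=r^RrF(r^RB)=r^RF(B).$$
Applying $r'$ gives $F(\phi B)=\phi F(B)$.

Now let $K$ be the algebra with coefficients in $D(\mathcal B^{op})$ given by the inclusion of $\mathcal B^{op}$. Any algebra $B$ extends to a colimit-preserving lax functor $\phi_B:D(\mathcal B^{op})\to\mathcal S$ with $B=\phi_BK$. Thus $F(B)=\phi_BF(K)$.

The lax functor $F(K):\mathcal B'^{op}\to D(\mathcal B^{op})$ is given on objects by the left adjoint of $f$. It therefore lands in the ordinary category $\mathcal B^{op}$, and we take $\psi=F(K)$. ∎

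**2.6. Twisted Hochschild cochains.** Let $\mathrm{Et}_G$ be the category of smooth affine $G$-varieties, with morphisms the equivariant étale maps $V\to U$ such that $V^g=V\times_UU^g$ for all $g$.

Let $\mathcal N(U)$ be the monoidal category of $\mathbb C$-linear endomorphisms of the presheaf $V\mapsto\mathrm{QCoh}(V)$ on $\mathrm{Et}_G/U$. Define presheaves of crossed algebras by
$$B^G(U)=\mathfrak z_G\mathcal N(U),\qquad E^G=(B^G)_e.$$
The superscript records the group, and we usually omit it.

Evaluation at $U$ is an equivalence $B(U)\to\mathfrak z_G\mathrm{End}(\mathrm{QCoh}\,U)$. To see this, recall from [ACH] that the target has cohomology
$$H^{j+c_g}(B_g(U))=\Gamma(U^g,\wedge^jT_{U^g}\otimes\omega_g),$$
read on each component of $U^g$. The complex $\mathrm{Hom}_{\mathcal N(U)}(g,1)$ is the limit of the complexes $\mathrm{Hom}(f^*g_*,f^*)$ over the twisted arrow category of maps $f:V'\to V$ above $U$. By flat base change and the condition on fixed loci, each term is equivalent to $\mathrm{Hom}(g_*,\mathrm{id})$ computed on $V'$. So the limit reduces to a limit over $V'$, which is the value at $U$.

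By (2.4), restriction to $H$ takes $B^G$ to $B^H$, and taking invariants gives $U\mapsto\mathcal{HH}([U/G])$. On the invariant affine open sets of $X$, which give a basis of $X/G$, the latter presheaf is $\mathcal{HH}_{[X/G]}$.

## 3. Definition of the weights

We now grade the operad which governs crossed algebras. We then state the three propositions from which Theorem A follows.

**3.1. The operad.** Let $\mathsf{PaB}$ be the unital operad in groupoids of parenthesized braids, a model for $E_2$. The automorphism groups in $\mathsf{PaB}(k)$ are the pure braid groups $P_k$. The braided structure of $\mathcal B_G$ is an action $\rho$ of $\mathsf{PaB}$.

Define an operad in groupoids $\mathcal Q_G$ whose colors are the objects of $\mathcal B_G$. An object of $\mathcal Q_G(y_1,\dots,y_k;y)$ is an object $t$ of $\mathsf{PaB}(k)$ together with a map $y\to t(y_1,\dots,y_k)$. Morphisms are the braids compatible with these maps. By (2.3), crossed algebras form a full subcategory of $\mathcal Q_G$-algebras in $D(\mathbb C)$.

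A pure braid sends a homogeneous tensor $u_1\otimes\dots\otimes u_k$ to $a_1u_1\otimes\dots\otimes a_ku_k$. The elements $a_i\in G$ depend only on the braid and on the degrees of the $u_i$. So $P_k$ acts through a finite quotient, and each component of $\mathcal Q_G(y_1,\dots,y_k;y)$ is a finite cover of $\mathsf{PaB}(k)$.

We use Hinich's rectification results [Hi]. Algebras in $D(\mathbb C)$ over such an operad are modeled by strict algebras over its chain operad. Quasi-isomorphic colored dg operads over $\mathbb C$ have equivalent homotopy theories of algebras. The same then holds for presheaves of algebras.

**3.2. Frobenius.** The group $\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$ acts continuously on the profinite completion $\widehat{\mathsf{PaB}}$ by operad automorphisms fixing the objects [Dr, Ih, Ho]. It acts on $\widehat P_2=\widehat{\mathbb Z}$ by the cyclotomic character. It preserves the subgroup $\widehat F_2=\langle x_{12},x_{23}\rangle$ of $\widehat P_3$, and acts there as on the fundamental group of $\mathbb P^1\smallsetminus\{0,1,\infty\}$ at the standard tangential base point.

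Put $N=3|G|$ and $T=\mu_N^{n+1}$. From now on we only use subgroups of $G$ and of $T$.

For each of these finitely many groups, $\rho$ extends to $\widehat{\mathsf{PaB}}$. The equation $\rho\gamma=\rho$ can be tested on the braiding and the associator, so it holds for all $\gamma$ in an open normal subgroup of the Galois group. By Chebotarev's theorem we may choose in this subgroup a Frobenius element $\gamma$ at a prime $p\equiv1\pmod N$. We also fix a prime $\ell\ne p$ and an isomorphism $\overline{\mathbb Q}_\ell\cong\mathbb C$.

Since $\rho\gamma=\rho$, the element $\gamma$ acts on the componentwise profinite completion of $\mathcal Q_G$, fixing objects. Take completed $\mathbb Z_\ell$-chains on the nerve of each component, sum over the components, and tensor with $\mathbb C$. This gives a dg operad $\widehat C_G$ with an automorphism $\gamma$.

Finite index subgroups of $P_k$ have finite classifying spaces and are good in the sense of Serre. Hence $C_*(\mathcal Q_G;\mathbb C)\to\widehat C_G$ is a quasi-isomorphism, and $\gamma$ acts locally finitely on homology.

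**3.3. Lemma.** *Let $R$ be $\mathbb C[s]$ or $\mathbb C[s^{\pm1}]$. Let $M$ be a complex of divisible $R$-modules with torsion cohomology. Then the inclusion of the torsion subcomplex of $M$ is a quasi-isomorphism.*

*Proof.* The quotient is $M\otimes_R\mathrm{Frac}(R)$, which is acyclic. ∎

**3.4. The graded operad.** Let $M$ be a complex with an automorphism $\gamma$. Let $M^\sharp$ be the complex of sequences $(m_i)_{i\in\mathbb Z}$ of $M$-valued polynomial forms on $[0,1]$ with $m_i(1)=m_{i+1}(0)$. We let $\gamma$ act by $(m_i)\mapsto(\gamma m_{i+1})$.

The functor $M\mapsto M^\sharp$ is lax symmetric monoidal, and the constant sequences give an equivariant quasi-isomorphism $M\to M^\sharp$. The terms of $M^\sharp$ are coinduced $\mathbb C[\gamma^{\pm1}]$-modules, hence divisible.

Let $\mathcal P_G$ be the torsion part of $\widehat C_G^{\,\sharp}$. By Lemma 3.3 it is a dg operad quasi-isomorphic to $C_*(\mathcal Q_G)$. It is the direct sum of the generalized eigenspaces of $\gamma$.

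Choose a homomorphism $v:\mathbb C^\times\to\mathbb Q$ whose restriction to $\overline{\mathbb Q}^\times$ is a $p$-adic valuation with $v(p)=1$. We will specify the valuation in (6.3). Give the generalized $\lambda$-eigenspace the *weight* $-v(\lambda)$. Weights add under composition.

A lax braided functor $\psi$ induces a map of operads over $\mathsf{PaB}$, whose completion commutes with $\gamma$. So, by Lemma 2.5, **restriction to a subgroup and taking invariants are induced by weight-preserving maps of operads.**

**3.5.** The same construction applied to $\mathsf{PaB}$ gives a graded operad $\mathcal P$. Its homology $\mathsf{Ger}$ is generated by the unit, the product and the bracket. The element $\gamma$ fixes the first two and multiplies the bracket by $p$. So $H_i(\mathcal P)$ has weight $-i$.

Truncating the weight $-i$ part in homological degree $i$ gives a zigzag of graded quasi-isomorphisms $\mathcal P\simeq\mathsf{Ger}$, as in [Pe]. This is the equivalence meant in Theorem A.

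**3.6. Definition.** Let $A$ be an algebra, or a presheaf of algebras, over one of these graded operads. Let $A^\epsilon$ be $A\otimes\mathbb C[\epsilon]/\epsilon^2$, with a homogeneous operation $o$ acting as $(1+\epsilon\,\mathrm{wt}(o))\,o$. A *weight operator* on $A$ is a section of $A^\epsilon\to A$ in the $\infty$-category of (presheaves of) algebras.

If $A$ is cofibrant, a weight operator is represented by a strict section $\mathrm{id}+\epsilon\theta$. Here $\theta$ is a chain map satisfying
$$\theta\,o(a_1,\dots,a_k)=\mathrm{wt}(o)\,o(a_1,\dots,a_k)+\sum_i o(a_1,\dots,\theta a_i,\dots,a_k).\tag{$*$}$$
We also write $\theta$ for the induced map on cohomology. Weight operators pull back along weight-preserving maps of operads.

**3.7. Proposition.** *The presheaves $E^G$ have weight operators which act on $H^j$ as multiplication by $j$ and are compatible with restriction to subgroups.*

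**3.8. Proposition.** *Every weight operator on $E^G$ extends to $B^G$, uniquely up to a contractible space of choices.*

**3.9. Proposition.** *For a suitable $v$, the resulting operator acts on $\wedge^jT_{U^g}\otimes\omega_g$ as multiplication by $j+\iota(g^{-1})$.*

**3.10. Proof of Theorem A.** Taking invariants gives a weight operator on $\mathcal{HH}_{[X/G]}$. Choose a cofibrant model $A$ for this presheaf over $\mathsf{Ger}$, and a strict operator $\theta$ satisfying $(*)$.

By Proposition 3.9, $\theta$ is diagonalizable on cohomology, with the eigenvalues asserted in the theorem. These are integers. Indeed, $g$ acts on its own sector by its determinant on the normal bundle, so only components of integral age have invariants.

Consider $A[[t]]\oplus A[[t]]\,dt$, with differential $d_A+dt\,\partial_t$ and operator $\theta+\partial_t$. It is a presheaf of dg Gerstenhaber algebras, and the operator satisfies $(*)$. The inclusion of $A$ is a quasi-isomorphism compatible with the operators.

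For every $\lambda\in\mathbb C$ the map $\theta+\partial_t-\lambda$ is surjective, since we can solve for the coefficients of a power series recursively. By Lemma 3.3, the subalgebra on which the operator is locally finite is quasi-isomorphic to $A$.

Let $\mathcal T_q$ be its generalized $q$-eigenspace. The eigenspaces with $q\notin\mathbb Z$ are acyclic, and $(*)$ gives the required rules for the product and bracket. Sheafifying $\bigoplus_{q\in\mathbb Z}\mathcal T_q$ finishes the proof. ∎

## 4. The untwisted sector

We deduce Proposition 3.7 from two theorems of Dolgushev, Tamarkin and Tsygan. Let $A=B^{\{e\}}$ be the presheaf of Hochschild cochains on $\mathrm{Et}_{\{e\}}$. Let $\mathcal D$ be the presheaf of normalized polydifferential Hochschild cochains.

**4.1.** The first theorem [DTT2, Theorem 1.2] concerns the operad of natural operations on the pair formed by an algebra and its Hochschild cochains. It states that this operad is quasi-isomorphic to chains on the Swiss cheese operad $\mathsf{SC}_2$, with $\mathrm{HH}^0$ acting on the algebra by multiplication. The part acting on cochains contains the brace operad as a quasi-isomorphic suboperad [BB].

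These operations preserve polydifferential cochains and commute with étale pullback. Restrict them along the map $E_1\otimes\mathsf{SC}_1\to\mathsf{SC}_2$ given by products of intervals. This makes $\mathcal O$ an associative algebra in modules over the $E_2$-algebra $\mathcal D$. Hence the presheaf $\mathrm{QCoh}$ is $\mathcal D$-linear, and (2.1) gives a map of presheaves of $E_2$-algebras $\mathcal D\to A$.

This map is an equivalence (compare [Th, Fa]). On $H^0$ it is the identity. On $H^1$ it is a map of projective $\mathcal O$-modules of rank $n$, and the bracket with $H^0$ provides a left inverse, so it is an isomorphism. Both cohomology rings are exterior algebras on $H^1$.

**4.2.** The second theorem is the main result of [DTT1, §§3–4]. Fix a quasi-isomorphism from the homotopy Gerstenhaber operad to the brace operad inducing the standard product and bracket. Then $\mathcal D$ is connected to $\wedge^*T$ by a natural zigzag of quasi-isomorphisms of nonunital homotopy Gerstenhaber algebras.

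The zigzag consists of bar and cobar constructions and inclusions of a coalgebra built from functions and vector fields. It is therefore functorial for étale maps.

We apply this to the quasi-isomorphism given by (3.5) and (4.1), rescaling the generators of $\mathsf{Ger}$ if necessary. The degree operator on $\wedge^*T$ gives a nonunital section of $A^\epsilon\to A$. It sends $1$ to an idempotent of $H^0(A^\epsilon)$ lifting $1$, which must equal $1$. A nonunital map of $E_2$-algebras which preserves the unit up to homotopy has a unique unital refinement [Lu, §5.4.4]. So $A$ has a weight operator acting on $H^j$ by $j$.

**4.3. Proof of Proposition 3.7.** Let $U\in\mathrm{Et}_G$. Elements of $G$ act on $U$ by étale maps, so the weight operator on $A(U)$ is coherently $G$-equivariant. By (2.2),
$$E^G(U)(y)=\mathrm{Hom}_G(y_e,A(U)).$$
Take the component $y_e\to\bigotimes_i(y_i)_e$ of a map $y\to\bigotimes_iy_i$. This is compatible with composition and is unchanged by pure braids. It defines a weight-preserving map of operads
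$$\mathcal P_G(y_1,\dots,y_k;y)\to\mathcal P(k)\otimes_{\mathbb Q}\mathrm{Hom}_G\Big(y_e,\bigotimes_i(y_i)_e\Big),$$
through which the action on $E^G$ factors. Thus the weight operator on $A$ induces one on $E^G$.

On algebras concentrated in degree $e$, restriction to $H$ simply restricts the group action. By the naturality in Lemma 2.5, the operator on $E^G$ restricts to the one on $E^H$. ∎

## 5. The rigidity of twisted sectors

This section proves Theorem C and Proposition 3.8. We translate derivations into deformations of a module category. These are controlled by the rational homology of the stabilizer groups, which is trivial.

**5.1.** Fix a map $V\to U$ in $\mathrm{Et}_G$. Let $\Lambda$ be either $\mathbb C$ or the square-zero extension $\Lambda_m=\mathbb C\oplus\mathbb C[m]$, where $m\ge0$. Put
$$\mathcal M=\mathcal M(B(U)),\qquad\mathcal M'=\mathcal M(E(U)),\qquad\mathcal C=\mathrm{QCoh}(V)\otimes_{\mathbb C}\mathrm{Mod}_\Lambda.$$
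There is a monoidal functor $i:\mathcal M'\to\mathcal M$. By (2.6), $\mathcal M$ acts on $\mathcal C$, and the pullback $\mathrm{QCoh}(U)\to\mathcal C$ is $\mathcal M$-linear.

Both $\mathcal M$ and $\mathcal M'$ are generated under colimits by invertible objects. So if the right adjoint of a module functor preserves colimits, it is again a module functor.

**5.2. Lemma.** *The action functor $a:\mathcal M\otimes_{\mathcal M'}\mathcal C\to\mathcal C$ has a fully faithful right adjoint which preserves colimits.*

*Proof.* We use two consequences of Neeman's classification [Ne], valid on any noetherian affine scheme. The structure sheaf of a closed subscheme generates all complexes supported on it, and the residue fields of all points generate the derived category.

Let $\Delta^g\subset U\times U$ be the graph of $g$. Since $U$ is smooth, $\mathcal O_{\Delta^g}$ is perfect. So $\mathcal M$ is the subcategory of $\mathrm{QCoh}(U\times U)$ generated by these sheaves. Likewise $\mathcal M'=\bigoplus_g\mathcal M_g$, where $\mathcal M_g$ consists of the complexes supported on $\Delta^g$.

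The functor $i$ is the sum of the inclusions. Its right adjoint $i^R$ is given by local cohomology along each graph. It is conservative and preserves colimits. Put
$$\mathbb A=i\,i^R(1)=\bigoplus_g\Gamma_{\Delta^g}\mathcal O_\Delta.$$
This is a $G$-graded algebra in $\mathcal M$, augmented by the counit $\mathbb A\to1$. Its summand of degree $g$ acts on $\mathrm{QCoh}(U)$ as the local cohomology functor $\Gamma_{U^g}$.

By the Barr–Beck theorem, $\mathcal M=\mathrm{LMod}_{i^R1}(\mathcal M')$ as a right $\mathcal M'$-module. Therefore
$$\mathcal M\otimes_{\mathcal M'}\mathcal C=\mathrm{LMod}_{\mathbb A}(\mathcal C).$$
Under this identification $a=1\otimes_{\mathbb A}-$. Its right adjoint is restriction along the augmentation, which preserves colimits. It remains to show that the counit
$$(1\otimes_{\mathbb A}1)\cdot c\longrightarrow c$$
is an equivalence for every $c\in\mathcal C$.

This condition is stable under shifts, colimits and $\mathcal M$-linear functors. The image of $\mathrm{QCoh}(U)$ generates $\mathcal C$. So it is enough to treat $c=\kappa(x)\in\mathrm{QCoh}(U)$, for a scheme-theoretic point $x$.

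Let $I_x$ be the subgroup $\{g:x\in U^g\}$. The map $\Gamma_{U^g}c\to c$ is an equivalence for $g\in I_x$, and its source is zero otherwise. Hence the $k$-th term of the bar construction is
$$\mathbb A^{k}\cdot c=\bigoplus_{I_x^k}c,$$
where the augmentation identifies each summand with $c$. The face maps commute with the augmentation and act on indices as in the nerve of $I_x$. The bar construction thus computes $H_*(I_x,\mathbb C)\otimes c$. This equals $c$, because $I_x$ is finite. ∎

**5.3. Lemma.** *The space $\mathrm{Map}_{E(U)/}(B(U),B(V)\otimes\Lambda)$ has contractible double loop space at the canonical map.*

*Proof.* We have $B(V)\otimes\Lambda=\mathfrak z_G\mathrm{End}_\Lambda(\mathcal C)$. By the adjunction (2.2), our space classifies the $\Lambda$-linear actions of $\mathcal M$ on $\mathcal C$ which extend the given action of $\mathcal M'$. It is the fiber over $\mathcal C$ of the forgetful map from the space of $\Lambda$-linear $\mathcal M$-modules to that of $\Lambda$-linear $\mathcal M'$-modules.

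The double loop spaces of these two spaces are the automorphism spaces of $\mathrm{id}_{\mathcal C}$ as an $\mathcal M$-linear and as an $\mathcal M'$-linear functor. Now the restriction functor
$$\mathrm{Fun}_{\mathcal M,\Lambda}(\mathcal C,\mathcal C)\to\mathrm{Fun}_{\mathcal M',\Lambda}(\mathcal C,\mathcal C)=\mathrm{Fun}_{\mathcal M,\Lambda}(\mathcal M\otimes_{\mathcal M'}\mathcal C,\mathcal C)$$
is precomposition with $a$. It has a left adjoint, precomposition with $a^R$, and $aa^R\simeq\mathrm{id}$ by Lemma 5.2. So it is fully faithful, and the two automorphism spaces agree. ∎

**5.4. Proof of Theorem C.** We work with presheaves on $\mathrm{Et}_G$. The same argument applies on any subcategory, such as the invariant affine open sets of $X$.

Choose cofibrant models over $\mathcal P_G$ such that $B$ is obtained from $E$ by attaching free cells. The derived relative derivations are then computed by the complex $\mathrm{Der}_E(B,B)$ of strict derivations vanishing on $E$.

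The space $\mathrm{Map}_{E/}(B,B\otimes\Lambda)$ is the limit of the spaces in Lemma 5.3 over the twisted arrow category. So it has contractible double loop space. The same is then true of the fiber over the identity of
$$\mathrm{Map}_{E/}(B,B\otimes\Lambda_m)\to\mathrm{Map}_{E/}(B,B).$$
The $k$-th homotopy group of this fiber is $H^{m-k}\mathrm{Der}_E(B,B)$. Hence this cohomology vanishes in degrees at most $m-2$. Since $m$ is arbitrary, the complex is acyclic. ∎

**5.5. Proof of Proposition 3.8.** Keep these models, and represent the given operator by a strict map $E\to B^\epsilon$ over $B$. If we forget differentials, $B$ is free over $E$. So there is an extension $\theta$ to $B$ which satisfies $(*)$ but may fail to commute with $d$.

The differential of $\mathcal P_G$ preserves weights. It follows that $[d,\theta]$ is an ordinary derivation of degree one. It is closed and vanishes on $E$. By Theorem C it equals $[d,\delta]$ for some $\delta\in\mathrm{Der}^0_E(B,B)$, and $\theta-\delta$ is the desired extension.

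The space of extensions is a torsor under the infinite loop space of $\mathrm{Der}_E(B,B)$, which is contractible. ∎

By uniqueness and Proposition 3.7, the resulting operators on the presheaves $B^G$ are compatible with restriction to subgroups.

## 6. Jacobi sums and ages

We prove Proposition 3.9, first for diagonal actions on affine space and then in general.

**6.1.** The products and the group action on $\bigoplus_gH^*(B_g)$ come from classes in $H_0(\mathcal Q_G)$, which have weight zero. So $\theta$ is an equivariant derivation of this ring. It is $\mathcal O$-linear, because it vanishes on $H^0(B_e)$.

Let $T=\mu_N^{n+1}$ act on $\mathbb C^n$. The first $n$ factors scale the coordinates and the last acts trivially. Fix one of the first $n$ factors, with coordinate $x$, and write $R=\mathcal O(\mathbb C^n)$.

For $g\ne1$ in this factor, $H^0(B_g)=0$ and $H^1(B_g)=(R/x)\,\sigma_g$. The group $T$ acts on $\sigma_g$ and on $x$ by inverse characters. We have
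$$\theta\sigma_g=w_g\sigma_g$$
for some $T$-invariant function $w_g\in R/x$.

**6.2. Lemma.** *Suppose that $g$, $h$ and $gh$ are nontrivial elements of this factor. There is a constant $C\ne0$ such that, for $f,f'\in R/x$,*
$$\langle f\sigma_g,\,x,\,f'\sigma_h\rangle=Cff'\sigma_{gh}.$$
*This Massey product has no indeterminacy.*

*Proof.* The indeterminacy vanishes because $H^0(B_g)=H^0(B_h)=0$. The other coordinates enter as a tensor factor, so we may take $n=1$. We must then compute in the dg category of the lines $y=ax$ in the plane.

Resolve each line by its two-term Koszul complex. Between the complexes for $a$ and $b$ we have the identity matrix $1_{ab}$, of degree zero, and the shift $\eta_{ab}$, of degree one. With suitable signs,
$$d\,1_{ab}=(a-b)\,x\,\eta_{ab}.$$
For $a\ne b$ the class of $\eta_{ab}$ spans $\mathrm{Ext}^1$. For distinct $a,b,c$, the Massey product $\langle\eta_{ab},x,\eta_{bc}\rangle$ is represented, up to sign, by
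$$\frac{1_{ab}}{a-b}\,\eta_{bc}+\eta_{ab}\,\frac{1_{bc}}{b-c}=\frac{a-c}{(a-b)(b-c)}\,\eta_{ac}\ne0.$$
The hypothesis on $g$ and $h$ says exactly that the three lines involved are distinct. ∎

**6.3. The weight of the Massey product.** Consider the maps $y^{g_1\cdots g_k}\to y^{g_1}\otimes\dots\otimes y^{g_k}$ which send $1$ to a tensor of group elements. They form a suboperad of $\mathcal Q_T$, whose spaces are Galois covers of $\mathsf{PaB}(k)$ with group $T^k$.

Decompose its chains under $T^k$. The complex which acts on inputs of degrees $g_i$ and characters $\chi_i$ computes $H_*(P_k,\mathcal L)$, where $\mathcal L$ is the character
$$x_{ij}\mapsto\big(\chi_i(g_j)\chi_j(g_i)\big)^{\pm1}.$$
The sign is fixed by our orientation conventions.

For the input pairs $(\sigma_g,x)$ and $(x,\sigma_h)$ this character of $P_2=\mathbb Z$ is nontrivial. The two complexes of binary operations are therefore acyclic, and in each of them the product $m_2$ is a boundary. Choose bounding chains $k_1$ and $k_2$, and let $m_3$ be the associativity homotopy. With the usual signs,
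$$z=m_3\pm m_2\circ_1k_1\pm m_2\circ_2k_2$$
is a $1$-cycle. By construction it evaluates to the Massey product of Lemma 6.2.

For the inputs $(\sigma_g,x,\sigma_h)$ the character is
$$x_{12}\mapsto g^s,\qquad x_{23}\mapsto h^s,\qquad x_{13}\mapsto(gh)^{-s},$$
with a fixed sign $s$. It is trivial on the center of $P_3=F_2\times\mathbb Z$. Hence $H_1(P_3,\mathcal L)=H_1(F_2,\mathcal L)$ is one-dimensional. By (3.2) it is an eigenspace in the first étale homology of the Fermat curve of degree $N$, and $\gamma$ acts on it as Frobenius.

We now use the theorems of Weil and Stickelberger [We; La, Chapter 1]. On the eigenspace with monodromies $a,b$, where $a,b,ab\ne1$, Frobenius acts by a Jacobi sum $J_{a,b}$, up to a root of unity. There is a unit $u$ modulo $N$, independent of $a$ and $b$, such that
$$v(J_{a,b})=\langle a^u\rangle+\langle b^u\rangle-\langle(ab)^u\rangle.$$
As $v$ runs through the primes of $\mathbb Q(\mu_N)$ above $p$, every unit $u$ occurs.

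We choose $v$ so that $su\equiv-1$. Then
$$\mathrm{wt}[z]=-\langle g^{-1}\rangle-\langle h^{-1}\rangle+\langle(gh)^{-1}\rangle.$$

**6.4. The linear case.** Apply $(*)$ on cohomology to $[z](\sigma_g,x,\sigma_h)$. By Lemma 6.2 we obtain
$$w_{gh}=\mathrm{wt}[z]+w_g+w_h.$$
So $\delta(g)=w_g-\langle g^{-1}\rangle$ satisfies $\delta(gh)=\delta(g)+\delta(h)$ whenever $g,h,gh\ne1$.

Let $\zeta$ generate $\mu_N$. Then $\delta(\zeta^k)=k\,\delta(\zeta)$ for $0<k<N$. Since $N\ge3$, we may take $g=\zeta^{N-1}$ and $h=\zeta^2$, which gives $N\delta(\zeta)=0$. Hence
$$w_g=\langle g^{-1}\rangle.$$

For $g$ in the last factor of $T$, the module $H^0(B_g)$ is generated by an element $\sigma_g$ with $\sigma_g^N=1$. This forces $\theta\sigma_g=0$.

For general $t=(t_i)\in T$, the Künneth formula shows that $H^*(B_t)$ is generated over $H^*(B_e)$ by the product of the classes $\sigma_{t_i}$ with $t_i\ne1$. Since $\theta$ is a derivation, it acts on $H^{j+c_t}(B_t)$ by $j+\iota(t^{-1})$.

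**6.5. Proof of Proposition 3.9.** Let $U\in\mathrm{Et}_G$, let $x$ be a closed point of $U^g$, and put $H=\langle g\rangle$. Diagonalize the action of $H$ on $T_xU$, and add a faithful character in the last factor. This embeds $H$ in $T$.

Equivariant local coordinates give an $H$-stable affine neighborhood $V$ of $x$ and an equivariant étale map $f:V\to\mathbb C^n$. For $h\in H$, the locus $V^h$ contains $x$ and is open and closed in $f^{-1}((\mathbb C^n)^h)$. After shrinking $V$, both maps in
$$U\longleftarrow V\longrightarrow\mathbb C^n$$
therefore belong to $\mathrm{Et}_H$.

By (5.5), the operators for $G$ and for $T$ both restrict to the operator for $H$. The $\mathcal O(V)$-module $H^*(B_g(V))$ is generated by classes pulled back from $\mathbb C^n$, and $\theta$ is $\mathcal O$-linear. So (6.4) gives the required formula on $V$. Such open sets cover $U^g$. ∎

This completes the proof of Theorem A.

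## 7. Consequences and open questions

**7.1. Proof of Corollary B.** Apply the Thom–Sullivan totalization to $\mathcal T$ on a finite affine cover of $X/G$. This gives a weight-graded dg Gerstenhaber model for the global Hochschild cochains.

The hypercohomology spectral sequence degenerates by (1.3), and it is the direct sum of the spectral sequences of the $\mathcal T_q$. Hence $\mathbb H^{p+q}(\mathcal T_q)\cong\mathrm{HT}^{p,q}([X/G])$, which proves (1).

For (2), apply homotopy transfer with a weight-preserving contraction. Each term of the $k$-ary operation contains $k-1$ brackets. Every operation is therefore homogeneous for the shifted weight $q-1$, and so is the Kuranishi map. This proves (3). ∎

**7.2. Example.** Suppose that $X$ is projective and connected, that $G$ acts faithfully, and that $H^2(X,\mathcal O_X)^G=0$. A class in $\mathrm{HH}^2$ is then a pair $(t,\pi)$. Here $\pi$ is an invariant bivector field, and $t\in\mathrm{HT}^{1,1}$ combines an equivariant deformation of $X$ with classes from fixed loci of codimension two.

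By Corollary B, the Kuranishi equations have the form
$$\kappa_0(t)=0,\qquad\kappa_1(t)(\pi)=0,\qquad\kappa_2(t)(\pi,\pi)=0,$$
with values in $\mathrm{HT}^{2,1}$, $\mathrm{HT}^{1,2}$ and $\mathrm{HT}^{0,3}$. They are at most quadratic in $\pi$, exactly as for a family of Poisson manifolds. No crepant resolution is assumed to exist.

**7.3. Other gradings.** The other choices of $v$ in (6.3) prove Theorem A with $\iota(g^{-1})$ replaced by $\iota(g^u)$, for any $u$ prime to $|G|$. So the grading of [CH] belongs to a Galois orbit of gradings, all of which exist on cochains.

**7.4. Open questions.**

1. Find an explicit model for $\mathcal T$, with operations given by integrals over Hurwitz spaces.
2. Extend Theorem A to the action on Hochschild chains, and to the framed little discs operad in the Calabi–Yau case.
3. Let $f:Y\to X/G$ be a projective crepant resolution of a Gorenstein orbifold. Is $\mathcal T$ equivalent to $Rf_*\wedge^*T_Y$ as a weight-graded homotopy Gerstenhaber algebra?
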